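\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,enumitem}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\cP}{\mathcal P}
\newcommand{\cN}{\mathcal N}
\newcommand{\KK}{\mathsf K}
\newcommand{\step}[1]{\medskip\noindent\emph{#1.}}

\title{The tree packing conjecture for trees of linear maximum degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that for every $\delta>0$ there is $c>0$ such that, for large $n$, trees $T_1,\dots,T_n$ with $v(T_s)=s$ pack into $K_n$ whenever the $\delta n$ largest of them have maximum degree at most $cn$. Nothing is assumed about the other trees. Previously the bound $cn/\log n$ was needed for all the trees. As a consequence, the approximate version of the tree packing conjecture holds with no degree restriction.
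\end{abstract}

\maketitle

\section{Introduction}

A \emph{packing} of graphs $G_1,\dots,G_t$ into a graph $H$ is a collection of edge-disjoint subgraphs of $H$ isomorphic to them. It is \emph{perfect} if no edge of $H$ is left over. Two problems about trees have driven much of the work on packing large graphs. One of them, Ringel's conjecture, is now known for all large trees~\cite{MPS,KS}. The other is due to Gy\'arf\'as~\cite{GL} and asks for a perfect packing of trees of different orders.

\begin{conjecture}[Tree packing conjecture]\label{conj}
Any trees $T_1,\dots,T_n$ with $v(T_s)=s$ pack into $K_n$.
\end{conjecture}

This is true if every tree is a star or a path~\cite{GL,ZL}. For arbitrary trees only the two ends of the sequence have been packed. Bollob\'as~\cite{Bol} packed the $\lfloor n/\sqrt2\rfloor$ smallest trees, and Janzer and Montgomery~\cite{JM} packed the $\eps n$ largest, for some small $\eps>0$.

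Results on the whole sequence have restricted the degrees. For bounded degree, an approximate version was proved by B\"ottcher, Hladk\'y, Piguet and Taraz~\cite{BHPT}, and the exact statement for large $n$ by Joos, Kim, K\"uhn and Osthus~\cite{JKKO}. Ferber and Samotij~\cite{FS} obtained an approximate version for degrees $O(n/\log n)$. The exact statement for such degrees was reached by Allen, B\"ottcher, Clemens, Hladk\'y, Piguet and Taraz, building on~\cite{ABHP,ABCT}.

\begin{theorem}[\cite{ABCHPT}]\label{thm:old}
There is $c>0$ such that, for large $n$, Conjecture~\ref{conj} holds whenever all the trees have maximum degree at most $cn/\log n$.
\end{theorem}

Random embeddings stop being concentrated at degree $n/\log n$. Beyond this point even an approximate version was missing. Janzer and Montgomery~\cite{JM} suggest such a version, with a linear degree bound or with none, as the next goal. A preprint of Chalise, Clark and Gnang~\cite{CCG} announces a proof of the whole conjecture by the polynomial method. We have not verified it and do not use it, and recent papers such as~\cite{Cis,JM} treat the conjecture as open.

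\subsection{Our results}
We remove the logarithm from Theorem~\ref{thm:old}, and for all but the largest trees we remove the degree condition altogether.

\begin{theorem}[main result]\label{thm:main}
For every $\delta>0$ there are $c>0$ and $n_0$ such that the following holds for $n\ge n_0$. Let $T_1,\dots,T_n$ be trees with $v(T_s)=s$, and suppose that $\Delta(T_s)\le cn$ for each $s>(1-\delta)n$. Then $T_1,\dots,T_n$ pack into $K_n$.
\end{theorem}

Any fixed $\delta$ gives the first corollary below. For the second, let the missing trees be paths.

\begin{corollary}
There is $c>0$ such that, for large $n$, Conjecture~\ref{conj} holds whenever all the trees have maximum degree at most $cn$.
\end{corollary}

\begin{corollary}
For every $\delta>0$ and large $n$, any trees $T_1,\dots,T_{\lfloor(1-\delta)n\rfloor}$ with $v(T_s)=s$ pack into $K_n$.
\end{corollary}

\subsection{Optimality}
Theorem~\ref{thm:main} does not settle Conjecture~\ref{conj} for large $n$. To do so would be to settle it for every $n$. Indeed, a spanning star uses all the edges at one vertex. So if $T_{k+1},\dots,T_n$ are stars, then $T_1,\dots,T_n$ pack into $K_n$ if and only if $T_1,\dots,T_k$ pack into $K_k$. An argument which only handles large instances must therefore assume something about the largest trees. We do not believe that our assumption is the weakest possible; see Section~\ref{sec:concl}.

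The results of~\cite{ABCHPT} also cover quasirandom host graphs, and there the bound $n/\log n$ is best possible by an example from~\cite{KSS}. Our theorem concerns complete graphs only and does not contain those more general results.

\subsection{Organisation}
Section~\ref{sec:outline} outlines the proof and Section~\ref{sec:tools} lists the results we quote. In Section~\ref{sec:main} we state three lemmas and deduce Theorem~\ref{thm:main}. Section~\ref{sec:round} contains a general rounding lemma. The three lemmas are proved in Sections~\ref{sec:ABC}--\ref{sec:paths}.

\section{Outline of the proof of our main theorem}\label{sec:outline}

We call the vertices of $K_n$ \emph{hosts}. The proof has four stages.

In Stage~A we find a \emph{fractional packing}. If the family contains large stars, the trees cannot be spread uniformly. Instead we arrange the hosts along $[0,1]$, so that the pairs of hosts form a triangle, and take the trees in decreasing order. Edges at vertices of very large degree remove a strip along one leg of the triangle, and the other edges remove a strip along the hypotenuse. This is a continuous form of the packing of stars and paths in~\cite{ZL}. It leaves no room for corrections. We create room by mixing it with a shifted copy of itself, which frees some of the largest trees to fill whatever the others leave.

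In Stage~B, the \emph{bulk embedding}, we round the fractional packing. As in~\cite{KS}, we use cyclic shifts for the largest degrees and a hypergraph matching for most of the edges. Other vertices of large degree are balanced deterministically. Their edges would give the hypergraph large codegrees, so we first allot these edges by random matchings in an ordinary bipartite graph.

In Stage~C, \emph{completion}, we embed the few vertices that Stage~B missed. For nearly spanning trees this needs an exchange argument. We also correct parities with leaves, as is done in~\cite{ABCHPT}.

What remains is a sparse leftover graph, a reserved graph of our choice, and parts of some trees which were set aside. In Stage~D, \emph{absorption}, we use these parts to cover the leftover, in the spirit of~\cite{BKLO}, and then to decompose the reserved graph. If the trees have many leaves, the last step is an orientation, as in~\cite{ABCT}, followed by a list edge-colouring. If they have few leaves, it uses terminal pairs, as in~\cite{ABCHPT}, and wheels, as in~\cite{KSO}, which we obtain from a triangle decomposition.

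\section{Tools}\label{sec:tools}

We write $V=V(K_n)$, and $\KK(X)$ and $\KK(X,Y)$ for complete and complete bipartite graphs on sets of hosts. A \emph{slot} is a pair $(s,v)$ consisting of the index of a tree and a host; a packing uses each slot at most once. We omit floors where they do not matter, and ``whp'' means with probability tending to~$1$.

An order on a rooted forest is \emph{top-down} if every vertex follows its parent. A vertex set is \emph{closed} if it contains the last common ancestor of any two of its vertices which have one. Closing a set at most doubles it. A vertex outside a closed set has at most one child in that set.

\begin{fact}\label{fact:cut}
Let $F$ be a rooted forest on at most $n$ vertices, let $X\subseteq V(F)$ and let $k\ge1$. There is a set $S\supseteq X$ with $|S|\le4(|X|+n/k)$ such that each component of $F-S$ has at most $k$ vertices and at most two neighbours in $S$. At most one of these is the parent of its top vertex (the \emph{upper anchor}), and at most one is a child of one of its vertices (the \emph{lower anchor}). No vertex of the component is adjacent to both.
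\end{fact}

\begin{proof}
Repeatedly select a lowest vertex whose subtree has more than $k$ vertices and discard that subtree. Close the union of $X$ with the selected vertices. Then add every vertex which has two neighbours in the resulting set.
\end{proof}

We use two concentration inequalities. Let $X_1,X_2,\dots\in[0,b]$ be revealed in turn, and let $Y$ be the sum of their conditional expectations. By Freedman's inequality~\cite{Fre}, the probability that $Y\le y$ and $|\sum X_i-Y|>\lambda$ is at most $2\exp(-\lambda^2/(2b(y+\lambda)))$. McDiarmid's inequality~\cite{McD} concerns a function of independent variables, the $i$th of which affects it by at most $b_i$. The function deviates from its mean by more than $\lambda$ with probability at most $2\exp(-2\lambda^2/\sum b_i^2)$.

\begin{lemma}\label{lem:match}
Fix $r$ and $0<a<1$. Let a hypergraph have at most $n^r$ edges, each with between $2$ and $r$ vertices, and let $\xi\ge0$ be a weighting of its edges. Suppose that each vertex lies in edges of total weight at most $1$, and each pair of vertices in edges of total weight at most $n^{-a}$. Let at most $n^r$ functions $\omega$ from the edges to $[0,r]$ be given, each with $\sum_e\xi(e)\omega(e)\le rn$. Then there is a matching $\mathcal M$ with $\sum_{e\in\mathcal M}\omega(e)=\sum_e\xi(e)\omega(e)\pm o(n)$ for every $\omega$.
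\end{lemma}

\begin{proof}
Ehard, Glock and Joos~\cite[Theorem~1.2]{EGJ} prove the following, for fixed $\alpha\in(0,1)$ and large $\Delta$. Take a hypergraph of fixed uniformity with degrees at most $\Delta$, codegrees at most $\Delta^{1-\alpha}$ and polynomially many edges in $\Delta$. Take polynomially many functions $\omega\ge0$ whose totals $\omega(E)$ are at least $\Delta^{1+\alpha}\max\omega$. Then some matching has $\omega$-weight $(1+o(1))\omega(E)/\Delta$ for every $\omega$.

Put $\Delta=n^{r+1}$. Replace each $e$ by $\lfloor\xi(e)\Delta\rfloor$ copies, padded with private new vertices to size $r+1$. Add $n$ disjoint stars of $\Delta$ new edges each, and let $\omega_0$ indicate these edges. Apply the theorem with $\alpha=a/(r+1)$ to $\omega_0$ and all the functions $\omega+\omega_0$.
\end{proof}

We also need the following known results. A path in a tree is \emph{bare} if its inner vertices have degree two.

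\begin{theorem}\label{thm:known}\leavevmode
\begin{enumerate}[label=\rm(\alph*)]
\item\label{k:st} Let $p_1,\dots,p_k\ge0$ sum to $1$. Any finite family of vectors in $[0,1]^D$ with sum $\sigma$ splits into $k$ classes such that the $i$th has sum $p_i\sigma\pm(2D+1)$ in every coordinate, and is empty if $p_i=0$.
\item\label{k:hax} \cite{Hax} If the vertices of a graph of maximum degree at most $d$ are split into non-empty classes of size at least $2d$, then some independent set meets every class.
\item\label{k:bkw} \cite{BKW} A bipartite multigraph has a proper edge-colouring from any lists in which each edge $xy$ has at least $\max\{\deg x,\deg y\}$ colours.
\item\label{k:hak} \cite{Hak} A graph $G$ has an orientation with prescribed out-degrees $d^+(u)$ if these sum to $e(G)$ and $e(G[W])\le\sum_{u\in W}d^+(u)$ for all $W$.
\item\label{k:tri} \cite{BKLO,Dro} A large graph $G$ with even degrees, with $3\mid e(G)$ and with minimum degree at least $0.99v(G)$ decomposes into triangles.
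\item\label{k:hs} \cite{HS} A graph of maximum degree less than $r$ has a proper $r$-colouring whose class sizes differ by at most one.
\item\label{k:bare} \cite{Kri} A tree $T$ with at most $l$ leaves contains at least $v(T)/(k+1)-2l$ vertex-disjoint bare paths of length $k$.
\end{enumerate}
\end{theorem}

For~\ref{k:st}, subtract the mean vector. By the Steinitz lemma~\cite{GS} the vectors can then be ordered so that all partial sums have supremum norm at most $D$. Cut this order into segments.

\section{The proof of the main theorem}\label{sec:main}

\subsection{Constants}
We may assume that $1/\delta$ is an integer and $\delta\le1/100$. It is convenient to assume $\Delta(T_s)\le cn$ for all $s>(1-3\delta)n$, which only renames $\delta$. Put $\nu=\delta/100$. We call $T_s$ a \emph{buffer tree} if $1-\delta-\nu<s/n\le1-\delta$. We use constants
\[
\delta\gg\rho\gg1/R\gg\eps\gg c\gg1/n,
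\]
where $R$ is a multiple of $1/\delta$. Put $\cN=[2\delta R]$, and let $m$ be any integer with $m=n/R-O(1)$.

\subsection{The packing stages}
Stages A--C produce a partition $V=V_1\cup\dots\cup V_R$ into \emph{parts}, with $|V_i|=m$ for $i\in\cN$ and $|V_i|=(1+o(1))m$ otherwise. We write $N=\bigcup_{i\in\cN}V_i$. The following definition records what Stage~D may ask to have set aside.

\begin{definition}[request]\label{def:request}
A \emph{request} consists of the following.
\begin{enumerate}[label=(R\arabic*)]
\item A graph $\cP$ on $[R]$, loops allowed, with maximum degree at most $\rho R$, every edge of which meets $\cN$. The \emph{reserved graph} $P$ is the union of the graphs $\KK(V_i,V_j)$ with $ij\in\cP$, where a loop gives $\KK(V_i)$.
\item At most $\rho n$ \emph{special} buffer trees. Each comes with a forest $F_s$, obtained from $T_s$ by deleting at most $\rho n$ vertices, and a set $I_s$ of at most $\rho R$ \emph{avoided} indices.
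\item At most two \emph{pinned} vertices in each $F_s$, each with an index in $I_s\cap\cN$. In total there are at most $m/2$ pinned vertices, and they use at most $\rho R$ indices.
\item Numbers $0\le b_{s,i}\le\Lambda_s/(20R)$ for special $T_s$ and $i\in\cN\setminus I_s$. Here $\Lambda_s$ counts the leaves of $T_s$ which lie in $F_s$ together with their neighbours.
\end{enumerate}
We require that
\begin{equation}\label{eq:count}
\eps n^2\le\sum_{s\text{ special}}\Big(e(T_s)-e(F_s)+\sum_ib_{s,i}\Big)-e(P)\le2\eps n^2 .
\end{equation}
Note that $\cP$ determines $e(P)$ up to $o(n^2)$, which is all the precision we need.
\end{definition}

\begin{lemma}[Stages A--C]\label{lem:ABC}
For every request there are a partition as above and a packing into $K_n$ of all non-special trees and all the forests $F_s$, except for some \emph{spare} leaves of special trees, with the following properties.
\begin{enumerate}[label=\rm(P\arabic*)]
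\item\label{P:deg} At each host, at most $\eps n$ edges of $P$ are used and at most $10\eps n$ edges outside $P$ are unused. If no vertex is pinned, no edge of $P$ inside $N$ is used.
\item\label{P:avoid} Pinned vertices lie on distinct hosts in their prescribed parts. No other vertex of $F_s$ lies in a part $V_i$ with $i\in I_s$.
\item\label{P:spare} Each spare leaf of $T_s$ hangs from a vertex in some $V_i$ with $b_{s,i}>0$, and at most $b_{s,i}+\eps n$ of them hang from $V_i$. From each host of $V_i$ hang $\sum_sb_{s,i}/m\pm\eps n$ spare leaves.
\item\label{P:ends} If $e^*$ edges of the special trees join embedded to deleted vertices, then at most $3e^*/n+\eps n$ of them start at any one host.
\item\label{P:par} Suppose that all $b_{s,i}$ are zero and all deleted vertices have degree two. Then at each host the degrees, taken in the trees $T_s$, of the vertices embedded there sum to $n-1$ modulo $2$.
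\end{enumerate}
\end{lemma}

\begin{lemma}[Stage D, many leaves]\label{lem:leaves}
Let $\beta>0$, let $c$ be small in terms of $\delta$ and $\beta$, and let $n$ be large. If at least half of the buffer trees have at least $\beta n$ leaves, then $T_1,\dots,T_n$ pack into $K_n$.
\end{lemma}

\begin{lemma}[Stage D, few leaves]\label{lem:paths}
Let $\beta$ and $c$ be small in terms of $\delta$, and let $n$ be large. If at least half of the buffer trees have at most $\beta n$ leaves, then $T_1,\dots,T_n$ pack into $K_n$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $\beta$ from Lemma~\ref{lem:paths}, and take $c$ small enough for both Lemma~\ref{lem:leaves} and Lemma~\ref{lem:paths}. One of the two applies.
\end{proof}

\section{Rounding a fractional packing}\label{sec:round}

In this section $\theta,1/C\gg\eta\gg1/q\gg c\gg1/n$.

\begin{definition}[fractional packing]\label{def:frac}
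We are given at most $n$ rooted forests $F_s$, each on at most $n$ vertices, with sets $H_s\subseteq X_s\subseteq V(F_s)$. The vertices of $H_s$ are \emph{major} and the others \emph{minor}. Each vertex $x$ has a probability distribution $\pi_x$ on $V$, a \emph{size} $d(x)\ge\deg x+1$, and \emph{weights} $w_1(x),\dots,w_5(x)\in[0,d(x)]$. This is a \emph{fractional packing} if the following hold.
\begin{enumerate}[label=(F\arabic*)]
\item Each forest has total size at most $4n$, and $|X_s|\le\sqrt c\,n$. The set $H_s$ is closed, has at most $n^{0.02}$ vertices, and contains all vertices of size greater than $n^{0.99}$.
\item\label{F:fix} Some major vertices are \emph{fixed}, meaning that $\pi_x$ is a point mass. All other vertices are \emph{free}. The fixed vertices form a packing, with at most $q$ of them in each forest and at each host. Join each forest to the hosts of those of its fixed vertices which have a free neighbour. The resulting graph has components of order at most $q$.
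\item Free vertices have size at most $\eta n$. Their distributions come from a list of at most $C$ distributions, each bounded by $C/n$.
\item\label{F:load} For all $s$ and all distinct hosts $u,v$ we have $\sum_xd(x)\pi_x(u)\le5n$,
\[
\sum_{x\in F_s\text{ free}}\pi_x(u)\le1+\theta\qquad\text{and}\qquad
\sum_{xy}\big(\pi_x(u)\pi_y(v)+\pi_x(v)\pi_y(u)\big)\le1+\theta .
\]
The last sum is over the edges of all the forests which have a free end. We call the displayed sums the \emph{loads} of the slot $(s,u)$ and of the edge $uv$.
\end{enumerate}
\end{definition}

\begin{lemma}[rounding lemma]\label{lem:round}
Given a fractional packing, there is a packing of induced subforests containing the sets $X_s$, with each embedded vertex $x$ in the support of $\pi_x$, such that the following hold.
\begin{enumerate}[label=\rm(B\arabic*)]
\item\label{B:rest} The unembedded vertices of each forest have total size at most $30\theta n$. Each component they induce sends at most two edges to embedded vertices.
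\item\label{B:wt} For each host $u$ and each $i$, the vertices at $u$ have total $w_i$-weight $\sum_xw_i(x)\pi_x(u)\pm30\theta n$. They send at most $30\theta n$ edges to unembedded vertices.
\item\label{B:block} Fix $s$ and a host $v$. The minor vertices of $F_s$ whose hosts are joined to $v$ by the image of an edge of some $F_{s'}[X_{s'}]$, $s'\ne s$, have total size at most $\theta n$. At most $100$ free major vertices of $F_s$ have hosts joined to $v$ by the image of an edge of some $F_{s'}[H_{s'}]$, $s'\ne s$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $K$ with $1/q\gg1/K\gg c$. Constants in $O(\cdot)$ may depend on $\theta,C,\eta,q$, and those in $O_K(\cdot)$ also on $K$.

\step{Step 1: cores and pieces}
Apply Fact~\ref{fact:cut} to $F_s$ with $k=K$. Let $X$ consist of $X_s$, the parents of major vertices, and the vertices of size greater than $K$. We get a \emph{core} of $O(n/K)$ vertices, and we call the components outside it \emph{pieces}. Every lower anchor is minor.

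The \emph{mass} of a major vertex is the total size of its minor neighbours. The mass of a minor core vertex is the total size of its neighbours in pieces. Each forest has total mass $O(n)$.

\step{Step 2: major vertices}
Give each free major vertex a vector in $[0,1]^D$, where $D=C+8$, with the following coordinates:
\begin{itemize}
\item its five weights, divided by $\eta n$;
\item for each listed $\pi'$, its number of neighbours in pieces with distribution $\pi'$, divided by $\eta n$;
\item its number of core neighbours, divided by our bound on the order of a core;
\item its mass divided by $4n$, and the number $1$.
\end{itemize}
Let $\sigma_\pi$ be the sum of the vectors of all free major vertices with distribution $\pi$.

Take $n^{0.9}$ \emph{boxes}, grouped into $n^{0.5}$ \emph{clusters} of $n^{0.4}$ boxes each. Put each component of the graph in~\ref{F:fix}, including isolated forests and hosts, into an independent random box. Whp each box has $O(n^{0.1})$ forests and hosts, and has $\pi$-measure $(1\pm n^{-0.04})n^{-0.9}$ for each listed $\pi$. Whp also the forests of each cluster contribute $n^{-0.5}\sigma_\pi\pm n^{0.3}$ to $\sigma_\pi$. Fix such an outcome. A fixed vertex belongs to the box of its host.

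Go through the forests one at a time, top-down. Send each free major vertex $x$ to a uniformly random allowed box in the cluster of its forest. A box is \emph{forbidden} if it holds a major vertex of the same forest. It is also forbidden if an edge between major vertices already joins it to the box of a placed neighbour of $x$.

While every box holds $O(n^{0.12})$ major vertices, only $O(n^{0.14})$ boxes are forbidden at any step. So $x$ enters a given box with conditional probability at most $(1+O(n^{-0.26}))n^{-0.4}$. By Freedman's inequality, whp the bound $O(n^{0.12})$ persists.

For a lower bound, fix a box $\gamma$. There are $O(n^{0.26})$ vertices $x$ whose forest has a fixed vertex in $\gamma$, or which have a fixed neighbour in one of the $O(n^{0.14})$ boxes eventually joined to $\gamma$. For any other $x$, the box $\gamma$ is forbidden with probability $O(n^{-0.26})$, given the earlier forests. Freedman's inequality now shows that whp every box receives $n^{-0.9}\sigma_\pi\pm O(n^{0.07})$ from each $\sigma_\pi$.

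In each box, and for each $\pi$, use Theorem~\ref{thm:known}\ref{k:st} to share the vertices among the hosts $u$ in proportion to $\pi(u)$. The rules for forbidden boxes ensure that this is a packing. Each host $u$ receives $\pi(u)\sigma_\pi\pm(2D+2)$. In particular, the major vertices at any host, fixed ones included, number $O(n^{0.02})$, have $O(n/K)$ core neighbours and have total mass $O(n)$.

Suppose that the second statement of~\ref{B:block} fails. Then $100$ free major vertices of $F_s$, none in the box of $v$, lie in boxes joined to that box by edges between major vertices of other forests. For each such coincidence there are at most $n^{0.02}$ choices of the vertex of $F_s$. There are $O(n^{0.12})$ choices, in expectation, of a major vertex in the box of $v$, and at most $n^{0.02}$ choices of its neighbour. The neighbour shares a box with the vertex of $F_s$ with probability $O(n^{-0.4})$. Different conditions are decided at different steps, so the total probability is $O(n^{-24})$. Hence whp the statement holds for all $s$ and $v$.

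\step{Step 3: minor core vertices}
Embed these forest by forest, top-down. As $H_s$ is closed, each has at most two embedded neighbours when its turn comes. Sample the host of $x$ from $\pi_x$, conditioned on being unused by $F_s$, lying outside the cluster of $F_s$, and being joined by unused edges to the hosts of these neighbours. Let $J$ be the graph of edges used by the cores.

\begin{claim}\label{cl:core}
Whp the following hold for all hosts $u,v$ and all $s$.
\begin{enumerate}[label=\rm(\roman*)]
\item\label{c:i} The core vertices at $u$ number $O(n/K)$, have $O(n/K)$ core neighbours, and have total mass $O(n)$.
\item\label{c:ii} Let $f$ be one of the weights, or the number of neighbours in pieces with a given distribution. The sum of $f$ over the minor core vertices at $u$ is $\sum f(x)\pi_x(u)\pm O(n/K)$, where $x$ runs over all minor core vertices.
\item\label{c:iii} The minor core vertices of $F_s$ in any one cluster have total size at most $n^{0.995}$. So do the minor core vertices at $u$ that belong to forests of any one cluster.
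\item\label{c:iv} The minor core vertices of $F_s$ joined to $v$ by core edges of other forests have total size $O(n/K)$.
\end{enumerate}
\end{claim}

\begin{proof}
Stop the process if~\ref{c:i} fails, with suitably large implied constants. Until then the conditioning excludes a set of measure $O(1/K)$. So $x$ goes to $u$ with conditional probability at most $(1+O(1/K))\pi_x(u)$. A minor vertex has size at most $n^{0.99}$ and mass at most $Kn^{0.99}$. Thus Freedman's inequality gives \ref{c:i}, \ref{c:iii} and the upper bound in~\ref{c:ii}.

For the lower bound, $x$ goes to $u$ with probability at least $\pi_x(u)$ unless $u$ is excluded. Ignore the $O(\sqrt n)$ forests which lie in the cluster of $u$ or have a major vertex at $u$. Condition on the earlier forests. With probability $O(1/K)$, an earlier minor vertex of $F_s$ takes $u$, or the parent of $x$ is minor and goes to $N_J(u)$. The only other reason to exclude $u$ is that $x$ has a major neighbour in $N_J(u)$. By~\ref{c:i}, all such $x$ together have size $O(n/K)\cdot O(n)$. Since $\pi_x(u)=O(1/n)$, the total loss is $O(n/K)$.

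For~\ref{c:iv}, each minor vertex of $F_s$ lands in the current $N_J(v)$ with probability $O(1/K)$. Afterwards, a pair $uv$ enters $J$ only when a minor vertex is put at one end and has a neighbour at the other. By~\ref{c:i}, the conditional probabilities of this sum to $O(1/K)$. Apply Freedman's inequality to both contributions.
\end{proof}

\step{Step 4: a distribution for each piece}
Fix cores as in the claim. For a piece $Q$ of $F_s$, define a random embedding top-down. Sample the host of $x$ from $\pi_x$, conditioned on avoiding:
\begin{itemize}
\item the hosts used by the core of $F_s$;
\item the $J$-neighbours of the hosts of its parent and of any adjacent anchor;
\item the clusters of $F_s$, of the hosts of the anchors, and of the hosts of earlier vertices of $Q$.
\end{itemize}
We call an outcome $e$ a \emph{placement}, and let $\mu(e)$ be $1-4\theta$ times its probability. A \emph{resource} is a slot or an edge of $K_n$. A placement uses the slots of its vertices and the images of all edges meeting $Q$.

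At each step a set of measure $O(1/K)$ is excluded. So, whatever happened earlier, $x$ goes to $u$ with probability at most $(1+O(1/K))\pi_x(u)$. Note that this error does not accumulate along the piece. In particular,
\begin{equation}\label{eq:spread}
\mu(e)\le(2C/n)^{v(Q)}.
\end{equation}
By Step~2 and Claim~\ref{cl:core}\ref{c:ii}, the number of edges from anchors at $u$ to vertices of pieces with a given distribution is within $C(2D+3)\eta n$ of its fractional value. As $\eta\ll\theta,1/C$, it follows from~\ref{F:load} that each resource is used by placements of total $\mu$-weight at most $1-2\theta$.

The proof of Claim~\ref{cl:core}\ref{c:ii} also gives, for each $u$ and $i$,
\begin{equation}\label{eq:piecewt}
\sum_{x\text{ in pieces}}w_i(x)\,\mathbf P(x\text{ goes to }u)=\sum_{x\text{ in pieces}}w_i(x)\pi_x(u)\pm O(n/K).
\end{equation}
Here we use that only $O(n/K)$ cores use $u$, that the anchors in $N_J(u)$ have total mass $O(n^2/K)$, and that the pieces anchored in the cluster of $u$ have total size $O_K(n^{3/2})$.

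\step{Step 5: ties}
Let $y$ be a major vertex of $F_s$ which is an anchor. Its host $u$ lies in the cluster of $F_s$. For each $v\ne u$, call the pair of resources $\{(s,v),uv\}$ a \emph{tie}. A placement which puts a child of $y$ at $v$ uses both resources. We say that it is \emph{tied}, with this tie. Each placement has at most one tie.

Let $p(\tau)$ be $n^{-0.05}$ plus the $\mu$-weight of the placements with tie $\tau$. Each resource lies in $O(n^{0.02})$ ties. So $p$ is a fractional matching in a bipartite graph between slots and edges, and it has total at most $1-\theta$ at each resource.

The \emph{block} of an edge $uv$ is the unordered pair of clusters of $u$ and $v$. The block of a slot $(s,v)$ is the pair of clusters of $F_s$ and $v$. Every tie lies within a block. By our conditioning, the resources of a placement lie in distinct blocks, apart from the two in its tie.

\begin{claim}\label{cl:block}
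Let $z$ be a piece or a resource, and let $\mathcal B$ be a block not containing $z$. The placements which use $z$ and a resource in $\mathcal B$ have total $\mu$-weight $O_K(n^{-0.005})$. The tied ones among them have total $\mu$-weight $O_K(n^{-1/2})$.
\end{claim}

\begin{proof}
We use~\eqref{eq:spread}, and the fact that each forest and each host has $O(n)$ edges at anchors. Summing the bound~\eqref{eq:spread} over all placements using $z$ gives $O_K(1)$. Using $z$ determines the hosts of at most two vertices of the piece. If the resource in $\mathcal B$ involves a further vertex of the piece, that vertex is confined to two clusters, and we gain a factor $O(n^{-1/2})$. Two cases remain.

In the first, $z$ is the image of an edge inside the piece. Then the other resource confines the forest, or the host of an anchor, to two clusters. Again we gain $O(n^{-1/2})$.

In the second, the two resources are the slot of a vertex and its edge to an anchor. The anchor is minor, since otherwise they lie in the same block. If it is an upper anchor, the placement is not tied, and Claim~\ref{cl:core}\ref{c:iii} gives the bound. If it is a lower anchor, we gain $O(n^{-1/2})$, because each core vertex is the lower anchor of at most one piece.
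\end{proof}

A fractional matching in a bipartite graph is a convex combination of matchings. So we can choose, independently in each block, a random matching containing each tie $\tau$ with probability $p(\tau)$. Call a resource \emph{loose} if no chosen tie contains it. A placement is \emph{present} if its tie, when it has one, is chosen and all its other resources are loose. Let $\xi(e)$ be $\mu(e)$ divided by the probability that $e$ is present. Then $\xi(e)=O_K(\mu(e))$ if $e$ is not tied, and $\xi(e)=O_K(n^{0.05}\mu(e))$ if it is.

\step{Step 6: the matching}
Form a hypergraph whose vertices are the pieces, the loose resources and the chosen ties. Each present placement $e$ gives an edge of weight $\xi(e)$, consisting of its piece, its tie and its other resources. A matching in this hypergraph extends our packing of the cores. By Claim~\ref{cl:block}, all weighted codegrees are $O_K(n^{-0.005})$.

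Condition on the matching in the block of a given vertex of the hypergraph. By independence, its expected weighted degree is at most $1$. For a loose resource, this is because the placements using it outside their ties have total $\mu$-weight less than the probability that it is loose. We apply McDiarmid's inequality to the other blocks, treating tied and untied placements separately. By Claim~\ref{cl:block}, the sums of squared effects are $O_K(n^{0.05}\cdot n^{-0.45})$ and $O_K(n^{-0.005})$ respectively. So whp all weighted degrees are at most $1+n^{-0.001}$.

We use the following functions $\omega$ of a placement:
\begin{itemize}
\item for each $s$, the total size it embeds in $F_s$;
\item for each $u$, its number of edges at anchors embedded at $u$;
\item for each $u$ and $i$, the $w_i$-weight it puts at $u$;
\item for each $s$ and $v$, the total size of the vertices of $F_s$ it puts in $N_J(v)$.
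\end{itemize}
Each takes values $O_K(1)$. Each is supported on the placements which use one of $O(n)$ given pieces, or one of the slots at a given host. A block contains $O(\sqrt n)$ of those slots. Summing Claim~\ref{cl:block} and applying McDiarmid's inequality as before, we find that whp $\sum_{e\text{ present}}\xi(e)\omega(e)=\sum_e\mu(e)\omega(e)\pm n^{0.999}$ for all these $\omega$.

Divide $\xi$ by $1+n^{-0.001}$ and apply Lemma~\ref{lem:match}. The first kind of function gives~\ref{B:rest}. The next two give~\ref{B:wt}, by Step~2, Claim~\ref{cl:core}\ref{c:ii} and~\eqref{eq:piecewt}. The last kind has $\sum_e\mu(e)\omega(e)=O(n/K)$, and with Claim~\ref{cl:core}\ref{c:iv} it gives the first statement of~\ref{B:block}.
\end{proof}

\section{Stages A--C (Proof of Lemma~\ref{lem:ABC})}\label{sec:ABC}

We insert further constants
\[
\eps\gg1/R'\gg\eps_0\gg\theta\gg1/C\gg\eta\gg1/q\gg c .
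\]
In this section constants in $O(\cdot)$ may depend on $\delta$. With $t=s/n$, we call $T_s$ \emph{tiny} if $t\le\theta$, \emph{lower} if $\theta<t\le1-\delta-\nu$, and \emph{upper} if $t>1-\delta$. A lower tree is \emph{centred} if $t\le1-3\delta$. An upper tree is a \emph{top tree} if $t>1-\eps_0$. Tiny trees are ignored until Stage~C. The remaining trees which are not centred have maximum degree at most $cn$.

Root each tree at a vertex which is not a leaf. In each centred tree with $t\ge1/10$, select two leaves. By Fact~\ref{fact:cut}, each tree has a set of at most $q_0=O(1/\eta)$ \emph{hubs} whose removal leaves components, called \emph{branches}, of order at most $\eta n/2$. We include among the hubs the root, the pinned vertices and the parents of the selected leaves. A vertex of a branch is \emph{even} or \emph{odd} according to its distance from the top of the branch. Thus the children of hubs are even or are hubs.

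\subsection{Stage A: the fractional packing}

\step{The continuous model}
Divide the ranges of $t$ belonging to lower and upper trees into intervals $I$, with $1-3\delta$ and $1-\eps_0$ among the endpoints. We make the ratio of the endpoints of each $I$ lie between $1+\theta/2$ and $1+\theta$. Put $e_I=\int_It\,dt$ and $t_I=e_I/|I|$. The trees of $I$ have $(e_I+o(1))n^2$ edges.

For a centred interval $I$, let $\lambda'_I$ be the proportion of these edges which join a hub to a child. Put $\lambda(t)=\lambda_I=(1-\theta)\lambda_I'+\theta$ for $t\in I$. For all other $t$ put $\lambda(t)=0$. Define
\[
a(t)=\int_t^1\lambda\qquad\text{and}\qquad g(t)=1-t-a(t).
\]
For each $I$ we define random points $x_I,y_I\in[0,1]$. Choose $t\in I$ with density proportional to $t$, choose $z\in[1-t,1]$ uniformly, and put $x_I=z-g(t)$ and $y_I=z$. If $I$ is lower, then with probability $\delta/2$ replace $y_I$ by $z-\nu$. If $I$ is upper, exchange $x_I$ and $y_I$ with probability $1/2$. These points are the positions of odd and even vertices respectively, and $a(t)$ is the position of the hubs.

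Let $W_0$ be the measure
\[
\sum_Ie_I\big((1-\lambda_I)\,\mathrm{Law}(x_I,y_I)+\lambda_I\,\mathrm{Law}(a(t),y_I)\big)
\]
on $[0,1]^2$ plus its reflection in the diagonal. We identify measures with their densities. For a symmetric density $W$, the \emph{degree} at $x$ is $\int W(x,y)\,dy$, and $\|W\|=\frac12\iint W$.

Consider the triangle $\{x\ge a(t),\ x+g(t)\le y\le1\}$, whose legs have length $t$. When $t$ decreases by $dt$, it loses a strip of width $\lambda\,dt$ along $\{a(t)\}\times[1-t,1]$. It also loses a strip of width $(1-\lambda)\,dt$ along $\{(z-g(t),z):z\in[1-t,1]\}$. Hence the upper intervals tile the band $0\le y-x\le\delta$. The unshifted lower intervals, together with $t\le\theta$, tile $\{y-x\ge\delta+\nu\}$. When shifted they tile $\{y-x\ge\delta,\ y\le1-\nu\}$. Therefore $W_0=1-\Gamma-\Gamma_0$, where $\Gamma_0\ge0$ comes from $t\le\theta$ and has degrees at most $2\theta$, and where for $x<y$
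\[
\Gamma(x,y)=(1-\tfrac\delta2)\mathbf 1[\delta<y-x\le\delta+\nu]+\tfrac\delta2\mathbf 1[y>1-\nu,\ y-x>\delta].
\]

Partition $[0,1]$ into \emph{classes}. These are the sets $a(I)$ for centred $I$, the interval $[a(0),1-2\delta]$, and $N^*=[1-2\delta,1]$. Since $a(0)\le1-3\delta$, all classes have length at least $\theta^3/2$. From now on all densities are averaged over classes.

Outside $N^*$ the degree of $\Gamma$ is at most $2\nu(1-\delta/2)+\nu\delta/2$. On $N^*$ it is at most $3\nu/2+\nu\delta/2+\nu/4$. The second term of $\Gamma$ has average $\nu/4$ on $N^*\times X$ for each class $X\ne N^*$, and average at least $\nu/5$ on $N^*\times N^*$. So
\begin{equation}\label{eq:Gamma}
\Gamma\text{ has degrees at most }2\nu(1-\delta/4),\quad\text{and}\quad\Gamma\ge\nu/5\text{ on }N^*\times[0,1].
\end{equation}
The densities of $x_I$ and $y_I$ are at most $1/t_I$. On $N^*$ they are smaller. If $I$ is lower, they are at most $(1-\nu/4)/t_I$ there, because $x_I\le1-\delta$ and the shifted $y_I$ misses $[1-\nu,1]$. If $I$ is upper and not top, they are at most $(1-\eps_0)/t_I$ there, because $z-g(t)$ misses $[1-g(t),1]$.

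\step{Fixed vertices}
Choose a set $N$ of $2\delta Rm$ hosts. List the hubs of each centred tree, and round their numbers of children up to multiples of $\theta^2n/q_0$. Group the trees which have the same interval and the same rounded list into \emph{units} of $q_1=2^{q_0+2}$ trees. Only a bounded number of units are incomplete. Give each unit its own $q_1$ hosts outside $N$, identified with $\mathbb Z_{q_1}$. This is possible, since there are at most $(1-3\delta)n$ centred trees.

Fix the $i$th hub of the $j$th tree of a unit at $j+2^i$. The differences $2^i-2^{i'}$ are distinct, so no edge is used twice. The hubs at a host $u$ of a unit from $I$ have $h_u\le(1+2\theta)t_In$ children in total.

Write $V=\{v_1,\dots,v_n\}$. For $j=1,\dots,n-1$, take a new selected leaf, give it a twin, and fix the two at $v_j$ and $v_{j+1}$. There are more than $1.7n$ selected leaves, and at each step only boundedly many would spoil the packing. We shall delete one leaf of each pair at the end.

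\step{Cells}
Each host $u$ is given a probability vector $\kappa_u$ on the classes. For $u\in N$ it is concentrated on $N^*$. A host $u$ of a unit from $I$ first \emph{commits} the share $(1-4\theta)h_u/(t_In)\le1$ to the class $a(I)$. These shares total at most $|a(I)|n$, and fall short of it by at most $5\theta|I|n$. All hosts outside $N$ divide the rest of $\kappa_u$ in the same proportions, chosen so that $\sum_u\kappa_u(X)=(1+o(1))|X|n$ for each class $X$. Then each host has uncommitted share $O(\theta)$ in the classes $a(I)$ altogether.

Each host also gets a \emph{phase} $\phi=(i,\phi_1,\phi_2,\phi_3)\in[R]\times[R']^3$, where $i$ is the index of its part. On $N$ we use the phases with $i\in\cN$, as equally as possible and with all $|V_i|=m$. Outside $N$ each unit, and each remaining host, gets an independent uniformly random phase with $i\notin\cN$. Whp each sum $\sum_u\kappa_u(X)$, and the edges inside branches in each centred interval, are shared equally among the phases up to a factor $1+o(1)$ or an additive error $o(n^2)$ respectively. Now fix the pinned vertices at distinct hosts of their parts.

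A \emph{cell} is a class $X$ together with a phase $\phi$ which occurs on it. Its measure is an equal share of $|X|$. Its distribution is proportional to $\kappa_u(X)$ on the hosts $u$ of phase $\phi$. We identify the cells of $N^*$, called \emph{$N$-cells}, with subsets of $N$. Free vertices will be \emph{labelled} by cells and given the corresponding distributions. If the labels of a set of edges have density $W$ on pairs of cells, scaled by $n^{-2}$, then these edges put load
\begin{equation}\label{eq:load}
(1+o(1))\sum_{X,Y}\kappa_u(X)\kappa_v(Y)\,W\big((X,\phi(u)),(Y,\phi(v))\big)
\end{equation}
on $uv$. Two phases are \emph{blocked} if their parts are adjacent in $\cP$. They are also blocked if one of the parts is in $N$ and they agree in $\phi_1$, $\phi_2$ or $\phi_3$. We use the same word for pairs of cells and of hosts.

\step{Labels of lower and upper trees}
Each branch of a tree from $I$ independently samples $(x_I,y_I)$. The classes of these points become the classes of its odd and even vertices. If neither class is $N^*$, the two phases are independent and uniform. Otherwise we proceed as follows.

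For a lower tree the even class is then $N^*$. Choose the odd phase uniformly. Choose the even phase uniformly among those not blocked with the odd phase, nor with the phase of the tree's unit if it has one.

For an upper tree, let the coordinates $\phi_1,\phi_2,\phi_3$ be uniform subject to differing in the two phases. Choose the two parts from a distribution which has uniform marginals, avoids $\cP$, and is within a factor $1\pm O(\rho)$ of uniform on the other pairs. To obtain it, start from the uniform distribution. Cancel the mass on each pair $(i,j)\in\cP$ by subtracting a multiple of $(i,j)+(i',j')-(i,j')-(i',j)$, averaged over all $(i',j')$ for which the last three pairs are not in $\cP$.

These choices refine $W_0$ to a density $W_1$ on pairs of cells, in which hubs have the phase of their unit. It vanishes on blocked pairs and equals $W_0$ on pairs with no $N$-cell. It is at most $(1+O(\rho))W_0$ on the other pairs, and its degrees are within $O(\rho)$ of those of $W_0$.

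\step{Labels of buffer trees}
Put $\Gamma'=1-W_1$ on unblocked pairs and $\Gamma'=0$ on blocked pairs. By~\eqref{eq:Gamma}, we have $\Gamma'\ge0$, and $\Gamma'\ge\nu/6$ on unblocked pairs containing an $N$-cell. The degrees of $\Gamma'$ are at most $2\nu(1-\delta/4)+O(\rho)$. If the buffer trees have $e_{\rm b}n^2$ edges in total, then $\|\Gamma'\|=e_{\rm b}-e(P)/n^2+O(1/R')$.

Each branch of a special tree samples its two cells with probability proportional to $\Gamma'$, restricted to the cells outside its avoided parts. A vertex is then labelled in a given part $V_i$, $i\in\cN\setminus I_s$, with probability at least $1/(14R)$. Consider the leaves counted by $\Lambda_s$ which are not hubs or neighbours of hubs and whose neighbour is labelled in $V_i$. Declare each of them spare with the probability that makes their expected number $b_{s,i}\pm q_0(cn+1)$. Remove the spare leaves and the deleted vertices.

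The remaining edges in branches of special trees have expected density at most $O(\rho)\Gamma'$. Subtract this from $\Gamma'$ to obtain $\Gamma''$. Each branch of any other buffer tree samples its cells with probability proportional to $\Gamma''$. By~\eqref{eq:count}, these trees leave a multiple of $\Gamma''$ unused whose norm lies between $\eps/2$ and $3\eps$. This unused density has degrees at most $7\eps$, and it is at least $\eps/24$ on unblocked pairs containing an $N$-cell. Since $e_{\rm b}\ge\nu(1-\delta-\nu)-o(1)$, the expected slot loads of every buffer tree are at most
\[
\frac{(1-\delta)\big(2\nu(1-\delta/4)+O(\rho)\big)}{2\nu(1-\delta-\nu)-O(\rho)}\le1-\frac\delta6 .
\]

\step{Hubs and exceptional edges}
Label each hub which is not fixed by any cell outside $N$ and outside the avoided parts of its tree. Let the size of a vertex be one more than its degree in $T_s$, counting twins. Let $H_s$ be the closure of the set of hubs, fixed vertices and vertices of size greater than $n^{0.99}$. Let $X_s=H_s$ for centred trees. For the other trees let $X_s$ also contain all neighbours of hubs. For special trees we restrict both sets to $F_s$.

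We make one modification for Stage~C. Let $y$ be a minor neighbour of a hub in a tree which is not centred. Suppose that $y$ is labelled in a part $V_i\subseteq N$ with $i$ odd, and has the same $\phi_3$ as the hub. Then we \emph{relabel} $y$: we choose its $\phi_3$ again, uniformly among the values not taken by its neighbours. This affects at most $q_0cn$ vertices of each tree. It creates no new blocked pair, and it multiplies expected densities by at most $1+2/R'$, only on pairs containing an $N$-cell. The unused density $\eps/24$ covers this increase. It changes expected degrees by $O(1/R')$.

Call an edge \emph{exceptional} if it meets a hub of a tree which is not centred, or if it joins a hub of a centred tree to its parent, another hub or a fixed leaf. All other edges lie on unblocked pairs. The exceptional edges with a free end put load $O(q_0C^2c)$ on any pair.

\step{Verification}
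Branches have order at most $\eta n/2$ and are labelled independently. By Chebyshev's inequality we can therefore fix labels in each tree so that the following are within $\eta^{1/3}n$ of their expectations, for all cells: the numbers of vertices and of edges with given labels, the total weights defined in Stage~B, and the numbers of flexible vertices defined in Stage~C. We can also ensure that each hub has within $n^{2/3}$ of the expected number of children with each label. As $\eta\ll\theta,1/C$, these errors change loads by at most $\theta$.

The slot loads of a lower or upper tree are $1+O(\theta)$ at most, since $s\le(1+\theta)t_In$. For lower trees on $N$, the factor $1+O(\rho)$ from the phases is outweighed by the factor $1-\nu/4$. We also see that
\begin{equation}\label{eq:room}
\text{a tree which is not a top tree has at most $(1-\eps_0/2)|Z|$ labels in each $N$-cell $Z$.}
\end{equation}

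The edges inside branches of lower and upper trees have density at most $1/(1-\theta)$ times their term in $W_1$, because $1-\lambda_I=(1-\theta)(1-\lambda_I')$. The term of $W_1$ for edges from $a(I)$ to a cell $Y$ has density $t_I\,\mathbf P(\text{even label }Y)/|Y|$, given the phase of the unit. So the edges from the hubs at $u$ to their children put on $uv$ exactly $1/(1-4\theta)$ times the contribution of the committed share of $u$ to~\eqref{eq:load}, up to $o(1)$. Hence all edge loads are at most $1+O(\theta)$.

Conversely, a host $u$ loses load only through blocked pairs, the unused part of $\Gamma''$, relabelling, the uncommitted shares and the errors above. Thus
\begin{equation}\label{eq:fracdeg}
\sum_x\deg(x)\pi_x(u)\ge n-\deg_P(u)-8\eps n .
\end{equation}

\subsection{Stage B: the bulk embedding}
Give each vertex five weights: its degree in the forest now being embedded, its number of exceptional edges, its degree if it lies in a top tree, its number of spare leaves, and its number of deleted neighbours. We have a fractional packing with $O(\theta)$ in place of $\theta$. Indeed, the non-trivial components in~\ref{F:fix} come from the units and the pinned vertices, and $\sum_xd(x)\pi_x(u)\le5n$ follows from the load bounds and the small number of special trees. Apply Lemma~\ref{lem:round}.

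By~\ref{B:wt}, each host is incident with $O(\theta)n$ exceptional edges. These are the only used edges on blocked pairs. If nothing is pinned, each of them has an end outside $N$. The vertices of top trees at any host have total degree at most $3\eps_0n$. Properties \ref{P:avoid}--\ref{P:ends} hold, the last two with errors $O(n/R')$. For~\ref{P:spare} we use that $\Gamma'$ is symmetric among the cells of each part in $N$.

\subsection{Stage C: completion}
We must still embed the tiny trees and the vertices missed in Stage~B. We also embed any spare leaves which hang from missed vertices, and no longer call them spare. In each tree all these vertices have total size $O(\theta)n$.

\step{Making room in the top trees}
At least half the vertices of a tree have degree at most two. In a top tree, discard those which are major or adjacent to a hub, and those with a child which is major or adjacent to a hub. Of the rest, keep a largest subset whose depths have the same parity and whose parents are either all major or all minor. This is an independent set of at least $n/10$ \emph{flexible} vertices.

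Call an $N$-cell \emph{good} for the tree if its part has odd index in the case of major parents, and even index in the case of minor parents. A neighbour of a flexible vertex is never relabelled if its cell is good. Put $\zeta=(RR'^3)^{-2}/100$, so that $\eps_0\ll\zeta$. Each unblocked pair $(Z,Z')$ of $N$-cells is chosen by a branch with probability at least $100\zeta$. So if $Z'$ is good, then at least $3\zeta n$ flexible vertices are embedded in $Z$ with all their neighbours embedded in $Z'$.

In each top tree and each $N$-cell, \emph{lift} $\theta^{1/3}n$ such flexible vertices, that is, remove them from the embedding. By~\eqref{eq:room}, every tree now has at least $\theta^{1/3}n$ free slots in every $N$-cell.

\step{Embedding the missed vertices}
By~\ref{B:rest} we can order the missed vertices so that each has at most two neighbours embedded before it, at hosts $p$ and $p'$ say. If there are fewer, choose the undefined hosts arbitrarily. Call an $N$-cell \emph{suitable} for $p,p'$ if its part is not avoided and is not adjacent in $\cP$ to the part of $p$ or $p'$, and if
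\[
\phi_1=\phi_1(p),\qquad\phi_2=\phi_2(p'),\qquad\phi_3\notin\{\phi_3(p),\phi_3(p')\}.
\]
Suitable cells exist. Their pairs with $p$ and $p'$ are blocked and are not in $P$.

Call a host \emph{full} once the vertices placed there in this step have total size more than $\sqrt\theta n$. Put each missed vertex in a free slot of a suitable cell, on a host which is not full and is joined to its embedded neighbours by unused edges. There are $O(\sqrt\theta)n$ full hosts, and each host has $O(\sqrt\theta)n$ used edges on blocked pairs. So this is always possible. Afterwards the vertices of top trees at any host have total degree at most $4\eps_0n$.

\step{Returning the lifted vertices}
Assign to the lifted vertices of each top tree distinct free slots of that tree. Let $x$ be a lifted vertex, let $v$ be the host assigned to it, and let its neighbours be at $p$ and $p'$. Choose a cell $Z$ suitable for $p,p'$ whose $\phi_3$ differs from $\phi_3(v)$. Then choose a good cell $Z'$ with $\phi_3=\phi_3(v)$ which is not blocked with $Z$. We require that the part of $Z'$ contains no pinned vertex and is not adjacent in $\cP$ to the part of $v$.

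An \emph{option} for $x$ is a flexible vertex $x'$ of the same tree, embedded in $Z$ with its neighbours in $Z'$, such that we can move $x'$ to $v$ and put $x$ at the old host of $x'$, using only unused edges. We claim that $x$ has at least $\zeta n$ options. At least $2\zeta n$ vertices $x'$ are still in the right cells. Used edges at $p$ and $p'$ rule out $O(\sqrt\theta)n$ of them.

A used edge from $v$ to $Z'$ is exceptional, since the edges used in the last step join different values of $\phi_3$. It belongs to another tree, and its end at $v$ is a hub. At most $q^2$ such edges come from centred trees, and they rule out at most $q^2cn$ vertices $x'$. Consider the others. By the first part of~\ref{B:block}, those which end at minor vertices of our tree rule out $O(\theta)n$ vertices $x'$. If $x'$ has a major neighbour, then $Z'$ lies in a part of odd index. Relabelling has ensured that an exceptional edge from $v$ to $Z'$ then has both ends major. So by the second part of~\ref{B:block}, at most $100cn$ further vertices $x'$ are ruled out. This proves the claim.

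Say that two options \emph{conflict} if they move the same vertex or use a common edge. A given $x'$ is an option for at most $\eps_0n$ lifted vertices. An option uses at most four edges. We claim that an edge $uw$ is used by at most $8\eps_0n$ options. If $\phi_3(u)=\phi_3(w)$, such an option moves a vertex with a neighbour at $u$ to $w$, or the other way round, and each tree assigns each host at most once. Otherwise the option puts a lifted vertex with a neighbour at $u$ at $w$, or the other way round, and each lifted vertex has at most one option at each host. In both cases the bound $4\eps_0n$ on the degrees of top trees at $u$ and at $w$ gives the claim.

So each option conflicts with at most $40\eps_0n\le\zeta n/2$ others. By Theorem~\ref{thm:known}\ref{k:hax} there is a choice of options without conflicts, and we carry it out.

\step{Parity}
For $j=1,\dots,n-1$ in turn, delete one of the twin leaves at $v_j$ and $v_{j+1}$, so that the congruence in~\ref{P:par} holds at $v_j$. Under the hypothesis of~\ref{P:par} it then holds at $v_n$ too, because the sum of all degrees and $n(n-1)$ are both even.

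Stage~C uses no edge of $P$ and no avoided part. It frees $O(\eps_0)n$ edges at each host, and it changes the counts in \ref{P:spare} and~\ref{P:ends} by $O(\sqrt\theta)n$. Property~\ref{P:deg} now follows from~\eqref{eq:fracdeg} and~\ref{B:wt}. \qed

\section{Stage D with many leaves (Proof of Lemma~\ref{lem:leaves})}\label{sec:leaves}

Let $h=\lceil4/\rho\rceil$ and $R=k^2$, where $k$ is a multiple of $h/\delta$ and $\rho,\beta\gg1/k\gg\rho_0\gg\eps$. All special trees will have at least $\beta n$ leaves.

\subsection{The request}
Put $Y_1=V_1\cup\dots\cup V_k$ and $Y_2=V_{k+1}\cup\dots\cup V_{2k}$. Split the other parts into sets $U_1,\dots,U_k$ of $k-2$ parts each. Reserve
\[
P=\KK(Y_1,Y_2)\cup\bigcup_{j\le k}\KK(V_j,U_j).
\]

\step{Covering trees}
For each ordered pair $(i,j)$ with $ij\notin\cP$, including $i=j$, we take a family of $f_0=m/(8R^2)$ \emph{covering trees}. Choose $i',i''\le2k$ with $ii',i'i''\in\cP$ and $i''\notin\{i,j\}$. The trees of the family avoid $i,j,i'$ and $i''$.

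To choose the vertices deleted from such a tree, root it and apply Fact~\ref{fact:cut}, with $X$ the root, to get components of order at most $\rho_0n$. Merge components which have no lower anchor and have the same upper anchor, so as to get at most $10/\rho_0$ groups of order at most $2\rho_0n$. Some group $B$ contains at least $\beta\rho_0n/11$ leaves. We delete $B$ and pin its at most two anchors.

Consider the vertices $x\in B$, other than the parent of the lower anchor, whose number $w(x)$ of leaf children is at least $\beta\deg(x)/100$. Their values $w(x)$ total at least $\beta\rho_0n/25$. So we can choose among them a set of \emph{sockets}, with $\sum w(x)\ge\beta\rho_0n/100$, whose depths have the same parity and for which either all $w(x)<n^{0.9}$ or all $w(x)\ge n^{0.9}$. By starting with twice as many trees, we may assume that the same alternative holds throughout each family. The \emph{home} of a vertex of $B$ or an anchor is $V_{i''}$ if its depth has the parity of the sockets, and $V_{i'}$ otherwise. The anchors are pinned to their homes.

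\step{Main trees}
Split each of $Y_1$ and $Y_2$ into $h$ blocks of $k/h$ parts. Each block gets $f=\rho n/(4h)$ \emph{main trees}, from which nothing is deleted. The trees of a block in $Y_2$ avoid $Y_1$. Those of a block in $Y_1$ avoid $Y_2$, and also the sets $U_j$ with $V_j$ in the block. For a main tree $T_s$ and a part $V_i$ of its block, define $b_{s,i}$ by
\[
\frac{fb_{s,i}}m=\begin{cases}km/2+(k-2)m+b_0&\text{if }V_i\subseteq Y_1,\\ km/2+b_0&\text{if }V_i\subseteq Y_2.\end{cases}
\]
All other $b_{s,i}$ are zero. With $b_0=0$ these numbers sum to $e(P)+o(n^2)$, and fewer than $m^2$ edges are deleted from covering trees. So some $b_0\in[-m,m]$ gives~\eqref{eq:count}. We have $b_{s,i}\le9hm/(\rho k)\le\beta n/(20R)$. Thus this is a request, and we apply Lemma~\ref{lem:ABC}.

\subsection{Covering the leftover}
Orient the unused edges outside $P$ arbitrarily. The family $(i,j)$ will cover those directed from $V_i$ to $V_j$, by putting sockets at their tails and leaves at their heads. All its other edges will lie in $P$. We treat the families one after another.

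Embed each set $B$ top-down. Let the sockets which are children of a vertex come immediately after that vertex, and leave the leaves of sockets until the end. When a tree reaches a socket it \emph{waits}, and the host of the socket's parent is its \emph{guide}. Every other vertex is put greedily in its home, joined by unused edges to its at most two embedded neighbours. We avoid hosts used by the tree, hosts of pinned vertices, current guides, and \emph{full} hosts. A host is full once the vertices put there greedily have total degree more than $f_0/100$.

Since $\rho_0$ is small, at most $m/10$ hosts are ever full. We shall see that the sockets of one family at one host have $\sum w(x)\le400\eps n$. So no host ever has more than $f_0/50$ used edges in $P$, and the greedy steps succeed. Waiting trees have distinct guides.

Consider the hosts $u\in V_i$ in turn. A waiting tree of the family is \emph{available} if its guide is joined to $u$ by an unused edge, it does not use $u$, and it is not a candidate, as defined below, for an edge into $u$. At most $f_0/10$ trees run out of sockets, because $\eps\ll\rho_0,\beta,1/R$. At most $f_0/50$ have an unusable guide, and $O(\eps n)$ are excluded for the other reasons. So at least $f_0/2$ trees are always available.

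\step{Small sockets}
Suppose that all $w(x)<n^{0.9}$. Let $D$ be the set of heads of uncovered edges from $u$ to $V_j$. Each host of $V_j$ is used by $O(\eps n)$ trees of the family. By averaging, some available tree has at least half of $D$ free. Put its socket $x$ at $u$, and cover $\min\{w(x),\lceil|D|/2\rceil\}$ of these edges with its leaves. Repeat until $D$ is empty. In all but $\log_2n+1$ steps, all $w(x)$ leaves are used. So the sockets at $u$ have $\sum w(x)\le10\eps n+n^{0.9}(\log_2n+1)$.

\step{Large sockets}
Suppose that all $w(x)\ge n^{0.9}$. Now we can afford only boundedly many sockets per edge. We give each edge ten random candidate trees and then use Hall's theorem, as in Pinsker's construction of concentrators~\cite{Pin}.

Round each $w(x)$ down to a power of two. Put the edges from $u$ to $V_j$ into distinct positions of an interval whose length is a power of two between $10\eps n$ and $20\eps n$. This length exceeds every $w(x)$. To \emph{fill} an interval of length $2^r$, draw a uniformly random available tree among those whose waiting socket has $w(x)\le2^r$. If $w(x)=2^r$, give the interval to this tree. Otherwise fill the two halves independently. By induction on $r$, each position is given to a uniformly random available tree.

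Fill the whole interval. Each tree which received an interval puts its socket at $u$. It becomes a \emph{candidate} for the edges $uv$ in the first interval it received, except when it already uses $v$. These trees then advance to their next sockets. We perform ten such rounds at $u$. Each uses at most $n^{0.1}$ sockets, whose original values $w(x)$ total at most $40\eps n$.

In one round, two given positions go to the same tree through different intervals with probability at most $2/f_0$. Indeed, if a proportion $p$ of the available trees have sockets shorter than the smallest dyadic interval containing both positions, then that interval is split with probability $p$, and the positions then get independent uniform trees from this proportion. Also, at most $10n^{0.1}$ trees of the family already use $v$. Hence, given the past and any set $S$ of $r$ trees, a round fails to give $uv$ a candidate outside $S$ with probability at most $2r/f_0+n^{-1/2}$.

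Fix $v\in V_j$. The probability that some $r$ edges into $v$ have fewer than $r$ candidates altogether, for some $r$, is at most
\[
\sum_{r=1}^{10\eps n}\binom nr^2\big(2r/f_0+n^{-1/2}\big)^{10r}=O(n^{-3}).
\]
Indeed, the $r$th term is $O(n^{-3})^r$ for $r\le\sqrt n$, and at most $2^{-r}$ for larger $r$. So we may assume that for every $v$ the edges into $v$ have distinct candidates. Cover each edge with a leaf of its candidate's socket. No socket is a candidate for more edges than it has leaves.

\medskip
In both cases, finally embed all remaining vertices of the sets $B$ greedily in their homes.

\subsection{Embedding the spare leaves}
Only the spare leaves remain. The unused edges lie in $P$ and are as many as the spare leaves. Each host has lost at most $m$ edges of $P$. Orient the unused edges between $V_j$ and $U_j$ towards $U_j$.

Let $G$ be the graph of unused edges of $\KK(Y_1,Y_2)$. We want to orient $G$ so that each host has as many out-edges as spare leaves. By~\ref{P:spare}, the required out-degrees in $G$ are $\deg_G(u)/2\pm4m$, and they sum to $e(G)$. A set $W\subseteq Y_1\cup Y_2$ with $|W|\le km$ sends at least $|W|(km/2-m)\ge8m|W|$ edges of $G$ to its complement. So the condition of Theorem~\ref{thm:known}\ref{k:hak} holds for both $W$ and its complement, and the orientation exists.

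Form a bipartite multigraph between the main trees and the hosts, with an edge $su$ for each spare leaf of $T_s$ hanging from $u$. Give this edge the out-neighbourhood of $u$ as its list. The list lies in parts avoided by $T_s$. Its size equals the degree of $u$ in the multigraph, which is at least $km/3$. By~\ref{P:spare}, the degree of $s$ is at most $10m/\rho\le km/3$. Theorem~\ref{thm:known}\ref{k:bkw} gives a proper colouring from these lists. Putting each spare leaf at the host which is its colour completes the packing. \qed

\section{Stage D with few leaves (Proof of Lemma~\ref{lem:paths})}\label{sec:paths}

Let $R=k^4$, where $k$ is a multiple of $1/\delta$ and $\rho\gg1/k\gg1/\ell\gg\beta,\eps$. Let $m$ be a multiple of $100\ell$, and put $\mu=k^3m$ and $g=\mu/100$. Constants in $O(\cdot)$ may depend on $\rho$. All special trees will have at most $\beta n$ leaves.

\subsection{The request}
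Choose disjoint unions of parts $M,M',A,Z\subseteq N$ with $|M|=|M'|=\mu$, $|A|=4\mu$ and $|Z|=\mu/k$. Reserve $\KK(M)$, $\KK(A,M\cup M')$ and $\KK(Z,M)$. In addition, join each part outside $Z\cup M$ to one part of $Z$, using each part of $Z$ at most $k^2$ times. Split $A$ into $2\mu$ \emph{terminal pairs} $(z,z^*)$, and these into $200$ groups of $g$ pairs. All special trees avoid $M\cup M'\cup A\cup Z$.

Each group gets $\mu$ \emph{main trees}. Of these, $3\tau$ have \emph{type} $3$ and the rest have type $2$, where $\tau$ is chosen below. From a main tree of type $r$ we delete the inner vertices of $g/\ell$ disjoint bare paths of length $(r+2)\ell+12$.

Split the parts into $\lceil10/\rho\rceil$ nearly equal blocks. For each pair of blocks, not necessarily distinct, take a family of $10\mu$ \emph{covering trees} which also avoid these blocks. From each we delete the inner vertices of $|Z|/\ell$ disjoint bare paths of length $10\ell$. All these paths exist by Theorem~\ref{thm:known}\ref{k:bare}.

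We delete $8\mu^2+6\tau\mu+O(\mu^2/k)$ edges, while $e(P)=8\mu^2+\mu^2/2+O(\mu^2/k)$. Increasing $\tau$ by one changes the first number by $O(n)$. So we can choose $\tau$, with $3\tau=\mu/4+O(\mu/k)$, such that~\eqref{eq:count} holds. Apply Lemma~\ref{lem:ABC}, with no pinned vertices and all $b_{s,i}=0$. By~\ref{P:deg}, no edge of $\KK(A,M\cup M')$ is used.

From now on we only embed vertices of degree two. So by~\ref{P:par} the following holds at all times.
\begin{equation}\label{eq:par}
\parbox{0.85\textwidth}{The number of unused edges at a host has the same parity as the number of edges from vertices at that host to unembedded vertices.}
\end{equation}

\subsection{Chains}
Cut each group into runs of $\ell$ terminal pairs. Each main tree of the group uses one bare path for each run. The middle of this path is embedded as a \emph{chain}
\[
w_0\;z_1\cdots z_1^*\;w_1\;z_2\cdots z_2^*\;w_2\;\dots\;z_\ell\cdots z_\ell^*\;w_\ell .
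\]
Each \emph{gap} $z_i\cdots z_i^*$ has length equal to the type of the tree, and its inner vertices are left unembedded for now. Identify both $M'$ and the main trees of the group with $\mathbb Z_\mu$. Give the symbols $w_i$ of all the runs distinct offsets in $\mathbb Z_\mu$. Tree $x$ puts the vertex with offset $o$ at $x+o\in M'$. This uses every edge of $\KK(A,M')$ exactly once.

Next, extend each end of a deleted path, and each end of a chain, by two reserved edges, first to $Z$ and then to $M$. In main trees, join the corresponding new ends by paths of length two inside $M$. There are $O(\mu^2/\ell)$ such tasks in total and $O(\mu/\ell)$ in each tree. By~\ref{P:ends}, at most $m/100$ extensions start at any host. Since $\ell$ is large, we can do all this greedily, putting at most $m/100$ new vertices at any host. The main trees now lack only their gaps.

\subsection{Covering the leftover}
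Let $G$ consist of the unused edges outside $\KK(M)\cup\KK(A,M)$. By~\eqref{eq:par}, every host outside $M$ has even degree in $G$. For a host of $A$, this is because it has $\mu$ gaps and $\mu$ unused edges to $M$.

A host outside $Z\cup M$ has at least $0.9m$ edges of $G$ to its reserved part of $Z$, and at most $10\eps n$ other edges. Pair each of the latter with one of the former, and pair the remaining edges among themselves. A host of $Z$ has at least $0.9\mu$ edges of $G$ to $M$ and at most $2\mu/k$ others. Pair its edges in the same way. There is ample choice to prevent the resulting trails from repeating a vertex. We have thus decomposed $G$ into at most $\mu|Z|$ \emph{short paths}. Each has length at most five, has both ends in $M$, and has at most two vertices outside $Z\cup M$. No host lies on more than $\mu$ of them.

Assign the short paths one at a time to covering trees. For a given path, use a family which avoids all its vertices. Choose a tree which has fewer than $|Z|$ short paths and does not yet use any vertex of this one. At most $\mu+6\mu+m<10\mu$ trees of the family are unsuitable.

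Each deleted path of a covering tree still lacks a subpath of length $10\ell-4$ with both ends in $M$. Insert up to $\ell$ of the tree's short paths into each such subpath. Join them up by paths inside $M$, of length at least two and of the right total length. This needs $O(\mu/k)$ new vertices in each tree and $O(\mu^2/k)$ in total, and each host is an end of $O(\mu/k)$ short paths. So it can be done greedily with at most $\mu/\sqrt k$ new vertices at each host. The covering trees are now complete.

\subsection{Filling the gaps}
The unused edges form $\KK(A,M)$ together with a graph $G_M$ on $M$ of minimum degree at least $0.99\mu$. All degrees of $G_M$ are even, by~\eqref{eq:par} and because $|A|$ is even. The gaps have $2\mu(2\mu+3\tau)$ edges in total, and this equals the number of unused edges. Hence $e(G_M)=6\tau\mu$.

By Theorem~\ref{thm:known}\ref{k:tri}, $G_M$ decomposes into $2\mu\tau$ triangles. Each of them meets fewer than $3\mu/2$ others. By Theorem~\ref{thm:known}\ref{k:hs}, we can give each of the $2\mu$ terminal pairs exactly $\tau$ vertex-disjoint triangles.

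Fix a terminal pair $(z,z^*)$. For each of its triangles $uvw$, take the paths $zuvz^*$, $zvwz^*$ and $zwuz^*$. For every other $u\in M$, take the path $zuz^*$. This gives $3\tau$ paths of length three and $\mu-3\tau$ of length two, and each host of $M$ lies on at most two of them. Over all terminal pairs, these paths decompose the unused edges.

It remains to match the paths of each terminal pair to the main trees of its group, respecting types and keeping each embedding injective. We treat the terminal pairs in turn. For each type there are equally many paths and trees, and at least $\mu/5$ of each. A main tree has used at most $2g+6g/\ell$ hosts of $M$, so it meets at most $5g$ of the paths. A host of $M$ has been used by at most $2g+m/100$ trees of the group, so each path meets at most $5g$ of the trees. Since $5g=\mu/20$, each path is compatible with more than half the trees of its type, and conversely. Hall's theorem gives the matching, and the packing is complete. \qed

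\section{Concluding remarks}\label{sec:concl}

For large $n$, Conjecture~\ref{conj} remains open only when one of the $\delta n$ largest trees has a vertex of degree greater than $cn$. We saw in the introduction that this case contains the conjecture for all small $n$. The following statement avoids that obstacle and seems the natural next aim. We have not been able to prove it.

\begin{conjecture}
For every $\delta>0$ and large $n$, Conjecture~\ref{conj} holds whenever all the trees have maximum degree at most $(1-\delta)n$.
\end{conjecture}

Lemma~\ref{lem:round} already allows fixed vertices of any degree, but our other stages use the degree bound. It lets the buffer trees fill an arbitrary sparse graph in Stage~A. It gives nearly spanning trees many options in Stage~C, and it provides many sockets in Stage~D. All three uses fail if the largest trees are double stars, and this would be the first case to consider.

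\end{document}
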